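# Simply connected four-manifolds with no smooth finite group actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed simply connected smooth four-manifolds which have no diffeomorphism of finite order other than the identity. The examples are homeomorphic to manifolds with smooth torus actions. The obstruction is an equivariant index identity, which we derive from $U(3)$-monopoles with three spinors.

## 1. Introduction

In dimension four, a topological manifold can have many more finite symmetries than its smooth structures do. Edmonds [E1] proved that every closed simply connected 4-manifold has a locally linear $\mathbb Z_p$-action for each prime $p>3$. Gauge theory has often been used to show that particular locally linear actions are not smooth (see the survey [E2]).

For example, Kiyono [Ki] found nonsmoothable actions of large prime order on spin 4-manifolds. Kato [Ka] proved a 10/8-type inequality for odd involutions. He used it to find nonsmoothable $\mathbb Z_2\times\mathbb Z_2$-actions whose proper subgroups are smoothable. Baraglia [B1] obtained further obstructions from families. Chen and Kwasik restricted homologically trivial symplectic actions [CK1] and the groups acting on certain exotic K3 surfaces [CK2].

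These results rule out given actions, given groups, or actions preserving an extra structure. One would like to know whether a smooth structure can rule out all actions at once. This is the smooth four-dimensional case of a question of Raymond and Schultz [BH, p. 260]: is there a closed simply connected manifold on which no finite group acts effectively? Puppe [P] found 6-manifolds without orientation-preserving actions, and Kreck studied the remaining orientation-reversing involutions (see [Kr] together with its erratum). Puppe's method uses only the cohomology ring, so by Edmonds' theorem it cannot apply in dimension four.

We answer the four-dimensional question.

**Theorem 1.1.** *Let $g>1200$ be odd. The topological manifold*
$$(2g^2+1)\,\mathbb{CP}^2\ \sharp\ (2g^2+16g+1)\,\overline{\mathbb{CP}}{}^2$$
*has infinitely many pairwise non-diffeomorphic smooth structures for which the identity is the only diffeomorphism of finite order.*

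For these structures every smooth action of a compact Lie group is trivial, and every Riemannian metric has trivial isometry group. The standard structure on the same manifold has an effective $T^2$-action [OR]. Four is the lowest dimension in which simply connected examples can exist.

The difficulty is that one manifold must resist all primes, and large primes act trivially on homology. Seiberg–Witten theory gives an inequality for the equivariant Dirac index [Fa, N, B2]. This suffices for $p=2$, but it weakens as $p$ grows. We prove an identity for this index which holds for all odd primes.

The proof localizes a moduli space of non-abelian monopoles to Seiberg–Witten moduli spaces. That idea is due to Pidstrigach and Tyurin [PT] and was developed by Feehan and Leness [FL]. Zentner [Z] studied $U(n)$-monopoles with one spinor. Dedushenko, Gukov and Putrov [DGP] localized the $U(1)$-equations with several spinors by rotating the spinors. We take as many spinors as the rank and add Taubes' large perturbation [T1]. This system has an isolated vacuum, as is familiar from non-abelian vortices [HT], and we show that this splits off a compact part of the moduli space. No gluing theorem for instantons is needed.

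Section 2 states the main theorems on group actions. Section 3 constructs the examples and deduces Theorem 1.1. Section 4 sets up the monopole equations, and Section 5 proves the main theorems.

## 2. Main Theorems

Let $X$ be a closed simply connected oriented smooth 4-manifold with $b_+\geq3$ odd. We identify $H_2$ with $H^2$ and put
$$h=\frac{1+b_+}{2},\qquad c=2\chi(X)+3\sigma(X),\qquad d(K)=\frac{K^2-c}{8}.$$
Let $p$ be a prime. Let $G=\mathbb Z_p=\langle\tau\rangle$ act smoothly and effectively on $X$, preserving the orientation. **We assume that $G$ acts trivially on $H^+(X)$.** Then $X^G\neq\emptyset$, since a free action would give $1+b_+=p(1+b_+)$.

A *$G$-line bundle* or *$G$-spin$^c$ structure* is one equipped with a lift of the action. An invariant line bundle or spin$^c$ structure has exactly $p$ lifts, which differ by characters of $G$. We write tensor products additively.

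Let $D(\mathfrak s)\in R(G)$ be the index of the Dirac operator of $\mathfrak s$. Let $I(L)\in R(G)$ be the index of $d^*+d^+:\Omega^1(L)\to\Omega^0(L)\oplus\Omega^+(L)$. Then
$$\dim D(\mathfrak s)=h+d(c_1(\mathfrak s)),\qquad \dim I(L)=-L^2-2h,\tag{2.1}$$
and $I(0)$ is $-2h$ times the trivial representation. For $V\in R(G)$, let $V^G$ be the multiplicity of the trivial representation.

The $G$-invariant Seiberg–Witten solutions for $\mathfrak s$ form a moduli space of expected dimension $2\delta(\mathfrak s)$, where $\delta(\mathfrak s)=D(\mathfrak s)^G-h$. It defines an integer $\overline{SW}(\mathfrak s)$, the invariant of the orbifold $X/G$, which is zero if $\delta(\mathfrak s)<0$. The following is known; see [B2, §6.6] and the earlier [Fa, N].

**Lemma 2.1.** *If $K$ is an invariant characteristic class with $d(K)=0$, then $SW(K)\equiv\sum_{\mathfrak s}a_{\mathfrak s}\overline{SW}(\mathfrak s)\pmod p$. The sum is over the lifts of $K$, and $a_{\mathfrak s}\not\equiv0$ whenever $\delta(\mathfrak s)=0$.*

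**Definition 2.2.** We call $\mathfrak s$ *basic* if $\overline{SW}(\mathfrak s)\not\equiv0\pmod p$. Let $\mathfrak B$ be the finite set of first Chern classes of basic $G$-spin$^c$ structures. We say that $K\in\mathfrak B$ is *exposed by* $\lambda\in H^2(X;\mathbb R)$ if it is the only point of $\mathfrak B$ at which $d(K)+\frac12\lambda\cdot K$ is maximal.

Our first main theorem is a general inequality.

**Theorem 2.3.** *Let $p$ be odd.*

1. *An exposed class has exactly one basic lift $\mathfrak s$, and $\delta(\mathfrak s)=0$.*
2. *Let $K_1,K_2$ be exposed by $\lambda_1,\lambda_2$, with basic lifts $\mathfrak s_1,\mathfrak s_2$. Every $G$-line bundle $L$ with $c_1(L)=\frac12(K_1-K_2)+\lambda_1-\lambda_2$ satisfies*
$$D(\mathfrak s_1-L)^G+D(\mathfrak s_2+L)^G+I(L)^G\le0.$$

The set $\mathfrak B$ depends on the action. The second main theorem uses only the ordinary Seiberg–Witten invariants of $X$.

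**Theorem 2.4.** *Let $p$ be odd. Let $\Lambda\subset H^2(X;\mathbb Z)$ be an isotropic lattice generated by finitely many classes $T_\alpha$, and let $K_0$ be orthogonal to $\Lambda$ with $K_0^2=c>0$. Suppose that $G$ fixes $\Lambda$ pointwise and fixes $K_0$. Suppose that the convex hull of $\{K: SW(K)\not\equiv0 \bmod p\}$ is*
$$\Pi=[-K_0,K_0]+\sum_\alpha m_\alpha[-T_\alpha,T_\alpha],\qquad m_\alpha\ge c+2.$$
*Then every vertex of $\Pi$ has a lift $\mathfrak s$ such that*
$$D(\mathfrak s+L)+\overline{D(\mathfrak s-L)}+I(L)=0\quad\text{in }R(G)$$
*for all $G$-line bundles $L$ with $c_1(L)\in\Lambda$.*

We apply this through the Lefschetz formula [AS]. For a component $C$ of $X^G$, let $z_C(L)$ be the root of unity by which $\tau$ acts on $L|_C$.

**Proposition 2.5.** *If $L$ has degree zero on every fixed surface, then*
$$\operatorname{tr}_\tau D(\mathfrak s+L)=\sum_Cz_C(L)D_C(\mathfrak s),\qquad \operatorname{tr}_\tau I(L)=\sum_Cz_C(L)I_C,$$
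*and $D_C(\mathfrak s+L)=z_C(L)D_C(\mathfrak s)$. The local terms have the following form.*

1. *If $p$ is odd and $C$ is a point, then $D_C=z/(s_+-s_-)$ and $I_C=-s_+/(s_+-s_-)$. Here $z^p=1$, and $s_+\neq s_-$ are the traces on the half-spin representations of the order $p$ lift of $d\tau$. Each has the form $\zeta+\zeta^{-1}$ with $\zeta^p=1$.*
2. *If $C$ is a surface with normal rotation angle $\vartheta$, then $I_C=-\frac12\big(\chi(C)+C^2\csc^2(\vartheta/2)\big)$.*
3. *If $p=2$, then $D_C=\pm\frac14$ at a point. Along a surface, $\tau$ acts on the positive spinors with eigenvalues $1$ and $-1$. This orients the surface, and $D_C=\frac14c_1(\mathfrak s)\cdot C$. The sign or orientation is reversed by adding an $L$ with $z_C(L)=-1$.*

## 3. Examples of manifolds without symmetry

In this section we prove Theorem 1.1, assuming the main theorems.

### 3.1. The construction

Let $g\ge5$ be odd, and let $\Sigma,\Sigma'$ be surfaces of genus $g$. Let $a_i,b_i$ be the standard curves on $\Sigma$. Let $a_j',b_j'$ be the standard curves in the handles $H_j$ of $\Sigma'$. Indices are taken modulo $g$. Fix a point $y_0\in\Sigma'$ outside the handles.

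For each $i$ choose disjoint subsurfaces $P_i,Q_i\subset\Sigma'\setminus\{y_0\}$ with connected boundaries, where $P_i$ contains $H_i$ and $H_{i+1}$, and $Q_i$ contains the other handles. In $P_i$ take two disjoint curves which cobound a surface of genus one and are homologous to $\sum_{H_j\subset P_i}a'_j$. Let $f_i$ be the product of opposite area-preserving Dehn twists along them. Define $f_i'$ in the same way in $Q_i$.

Cut $\Sigma\times\Sigma'$ along each $a_i\times\Sigma'$ and reglue by $f_i$. Cut it along each $b_i\times\Sigma'$ and reglue by $f_i'$. Since $f_i$ and $f_i'$ commute, we obtain a symplectic surface bundle $Z\to\Sigma$, with fibre $F$ and section $S=\Sigma\times\{y_0\}$. The monodromy is trivial on homology, so
$$H_2(Z)=\langle F,S\rangle\oplus\big(H_1(\Sigma)\otimes H_1(\Sigma')\big),$$
with the intersection form of the product.

Take four parallel copies $a_i^0,\dots,a_i^3$ on one side of $a_i$, numbered so that $a_i^0$ is farthest from $a_i$. Do the same for $b_i$. Put $c_{ij}^k=a_i^k$ if $H_j\subset P_i$, and $c_{ij}^k=b_i^k$ otherwise. Then $Z$ contains the pairwise disjoint Lagrangian tori
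$$T^1_{ij}=c^1_{ij}\times a'_j,\qquad T^2_{ij}=c^2_{ij}\times b'_j,\qquad T^3_{ij}=c^3_{ij}\times(a'_j+b'_j),$$
$$U_i=a_i^0\times a_i',\qquad U_i'=b_i^0\times b'_{i+2}.$$
Here $a_j'+b_j'$ denotes a simple curve in $H_j$ in that class. Put $\Lambda_{ij}=\langle T^1_{ij},T^2_{ij}\rangle$ and $\Lambda=\bigoplus\Lambda_{ij}$. This is a Lagrangian summand of $H_1(\Sigma)\otimes H_1(\Sigma')$, of rank $2g^2$.

**Lemma 3.1.** *The canonical class of $Z$ is $K_0=(2g-2)(F+S)+\Theta$ with $\Theta=\sum_{i,j}\pm2T^1_{ij}$. The Seiberg–Witten series of $Z$ is $\pm(e^{K_0}+e^{-K_0})$.*

*Proof.* Let $SW(K)\neq0$. The adjunction inequality [KM] for the tori, $F$ and $S$ gives $K\in xF+yS+\Lambda$ with $|x|,|y|\le2g-2$. Since $2xy=K^2\geq8(g-1)^2$, we have $x=y=\pm(2g-2)$. The symplectic class vanishes on $\Lambda$, so it takes the same value on $K$ as on $\pm K_0$. Taubes' theorems [T1] give $K=\pm K_0$ and $SW(K_0)=\pm1$. The two coefficients agree because $(\chi+\sigma)/4=(g-1)^2$ is even.

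It remains to find $\Theta\in\Lambda$. Let $\gamma$ be a curve in $H_j\subset P_i$. Carry it around $b_i^0$, and close the resulting cylinder by a chain in $P_i$. This gives a cycle $Y_\gamma$ in the class $\pm b_i\otimes\gamma$. Up to sign, $K_0\cdot Y_\gamma$ is the difference of the winding numbers of $\gamma$ and $f_i(\gamma)$ in a trivialization of $TP_i$ (compare [J]). The winding numbers of the two twisting curves differ by $2$, by the Poincaré–Hopf theorem. Hence $K_0\cdot Y_\gamma=\pm2\,\gamma\cdot a'_j$. The case $H_j\subset Q_i$ is the same, and these cycles are dual to $\Lambda$. ∎

Put
$$n=4g^2+16g+4,\qquad \nu=16g+1,$$
and let $N>n$ be a power of $2$. Write $T_\alpha$ for the $3g^2$ tori $T^k_{ij}$. Put $N_\alpha=N$ if $k=1$, and $N_\alpha=2N$ if $k=2,3$. Choose distinct odd integers $k_\alpha\ge3$ and knots with Alexander polynomials
$$\Delta_\alpha(t)=t^{N_\alpha}+t^{-N_\alpha}+k_\alpha(t+t^{-1}-2)-1.$$
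Such knots exist because $\Delta_\alpha$ is symmetric and $\Delta_\alpha(1)=1$.

Define $X$ by taking the fibre sum of $Z$ with a rational elliptic surface $E(1)$ along each $U_i$ and $U_i'$, and performing Fintushel–Stern knot surgery [FS] along each $T_\alpha$. In each knot surgery, the circle factor and the meridian of the knot are glued to push-offs of the two factors of $T_\alpha$.

**Lemma 3.2.** *The manifold $X$ is simply connected, with $\chi=n$, $\sigma=-16g$ and $b_+=2g^2+1$. The lattice $\Lambda$ is primitive in $H_2(X)$, and*
$$SW_X=\pm(e^{K_0}+e^{-K_0})\prod_\alpha\Delta_\alpha(e^{2T_\alpha})\prod_i(e^{U_i}-e^{-U_i})(e^{U'_i}-e^{-U'_i}).\tag{3.1}$$

*Proof.* The section, and a fibre over a point outside the handles of $\Sigma$, survive in $X$. Their standard curves are freely homotopic, away from all the tori, to push-offs of curves in the $U_i$ and $U_i'$. The complement of a fibre in $E(1)$ is simply connected. So the section and the fibre map trivially to $\pi_1(X)$.

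We show by induction on $k$ that the piece inserted at $T_{ij}^k$ also maps trivially. Its group is normally generated by the two push-offs. The push-off of $c^k_{ij}$ slides into the section without meeting a torus. The other slides outwards into the fibre. It meets only tori over the curves $c_{ij}^l$ with $l<k$, whose meridians are already trivial. This completes the induction. Thus $\pi_1(X)$ is a quotient of $\pi_1(Z)$ in which the section and the fibre die, and it is trivial.

Each fibre sum adds $12$ to $\chi$ and $-8$ to $\sigma$. The cycles $Y_\gamma$ can be capped off in the inserted pieces, so $\Lambda$ is primitive.

The first homology groups of the $U_i$ and $U_i'$ sum directly to $H_1(Z)$. Hence their complement has no essential rim tori, and classes orthogonal to them pass unambiguously to $X$. By the product formula along 3-tori [T2, MT, FS], a fibre sum with $E(1)$ along such a torus $U$ multiplies the series by $e^U-e^{-U}$. A knot surgery along an essential torus $T$ multiplies it by $\Delta(e^{2T})$. ∎

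The classes in (3.1) are congruent modulo $2$ to $\sum(U_i+U_i')\neq0$, so the intersection form is odd. By Freedman's theorem, $X$ has the homeomorphism type in Theorem 1.1. Different values of $N$ give different diffeomorphism types.

The Newton polytope of (3.1) is $\Pi=[-K_0,K_0]+\sum m_\alpha[-T_\alpha,T_\alpha]$. Here $m_\alpha=2N_\alpha+1$ if $T_\alpha$ is homologous to some $U_i$ or $U_i'$, and $m_\alpha=2N_\alpha$ otherwise. All vertices have coefficient $\pm1$. Also $K_0^2=c=8(g-1)^2$ and $m_\alpha>2n\ge c+2$.

### 3.2. Homology and fixed points

**Proposition 3.3.** *Every diffeomorphism $f$ of $X$ fixes $K_0$ and fixes $\Lambda$ pointwise. If $f$ has finite order, it acts trivially on $H^+(X)$, and its fixed subspace in $H^2(X;\mathbb R)$ has codimension at most $\nu$.*

*Proof.* Since $\sigma\ne0$, $f$ preserves the orientation. It multiplies $SW_X$ by the sign of its action on the orientation of $H^+$, so it permutes the edges of $\Pi$. The coefficients along an edge determine its direction, because the $k_\alpha$ are distinct. Thus $fK_0=\epsilon K_0$ with $\epsilon=\pm1$, and $fT_\alpha=\pm T_\alpha$. As $T^3_{ij}=T^1_{ij}+T^2_{ij}$, the map $f$ acts on $\Lambda_{ij}$ by a single sign $\epsilon_{ij}$.

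The class $K_0-\Theta$ is divisible by $2g-2\geq8$. So is
$$f(K_0-\Theta)-\epsilon(K_0-\Theta)=\sum\pm2(\epsilon-\epsilon_{ij})T^1_{ij}.$$
Since $\Lambda$ is primitive, all $\epsilon_{ij}$ equal $\epsilon$.

The real span $V$ of $\Lambda$ and $K_0$ is positive semidefinite of dimension $b_+$. It is therefore a complement to every maximal negative definite subspace. If $\epsilon=-1$, then $f$ reverses the orientation of $H^+$, as $b_+$ is odd. This is impossible because (3.1) is unchanged by $K\mapsto-K$. So $f$ is the identity on $V$.

If $f$ has finite order, choose an invariant metric. Then $H^+\cong H^2/H^-\cong V$ equivariantly. The fixed subspace is nondegenerate and contains $V$, whose radical has dimension $2g^2$. Its dimension is therefore at least $4g^2+1=b_2-\nu$. ∎

It suffices to exclude actions of prime order. Suppose that $G=\mathbb Z_p$ acts effectively. By Proposition 3.3 we are in the setting of Section 2. The fixed set consists of points and orientable surfaces. Its total Betti number is at most $n$ by Smith theory, and its Euler characteristic is at least $n-2\nu$ by the Lefschetz formula. Hence $b_1(X^G)\le\nu$.

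Let $s$ be the sum of the self-intersections of the fixed surfaces. For $p=2$, the $G$-signature theorem gives $s\ge\sigma>-\nu$. For odd $p$, average the theorem over the nontrivial elements of $G$. The surfaces contribute $s(p+1)/3$, and each point contributes at most $(p-2)/3$. The total is at least $\sigma\geq-n$. Thus $s\ge-n$ in all cases.

By (3.1), $X$ has simple type. The adjunction inequalities [KM, OS] give $|K\cdot C|+C^2\le b_1(C)$ for every fixed surface $C$ and every class $K$ in (3.1). For a sphere, apply them after adding a trivial handle. Summing gives
$$\sum_C|K\cdot C|\le\nu-s.\tag{3.2}$$
The right side is at most $2n$. If $T_\alpha\cdot C\neq0$, some vertex has $|K\cdot C|\ge m_\alpha>2n$. Therefore **$\Lambda$ is orthogonal to every fixed surface**.

The exponents of the $z_C(L)$ define a linear map
$$w:\Lambda/p\Lambda\longrightarrow\mathbb F_p^{\pi_0(X^G)}/\text{constants}.$$

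**Lemma 3.4.** $\dim\ker w\le\nu$.

*Proof.* If $w(L)=0$, some lift of $L$ is equivariantly trivial over $X^G$. The localization formula modulo $p$ then gives $L\cdot L'\equiv0$ for every invariant integral class $L'$. The invariant lattice is primitive of corank at most $\nu$, and $\Lambda/p\Lambda$ injects into $H^2(X;\mathbb F_p)$. ∎

### 3.3. $\mathbb Z_2$-actions

**Proposition 3.5.** *If $g>1200$, then $X$ has no smooth involution.*

*Proof.* Let $SW(K)$ be odd. By Lemma 2.1, some lift $\mathfrak s$ has $D(\mathfrak s)^G\ge h=\dim D(\mathfrak s)$. Hence $4\operatorname{tr}_\tau D(\mathfrak s)\ge4h>n-\nu$. By (3.2), the surfaces contribute at most $2\nu$ to this number. So at least $n-3\nu$ components of $X^G$ are points with positive sign, and there are at most $3\nu$ other components. It follows that at most $(n+1)^{3\nu}$ patterns of signs and orientations occur as $K$ varies.

In each $\Lambda_{ij}$, the corresponding factor of (3.1) has an edge carrying the polynomial $\Delta_\alpha(e^{2T^3_{ij}})$. Two of its odd coefficients belong to spin$^c$ structures which differ by $(2N-1)T^3_{ij}$. This gives $2^{g^2}$ spin$^c$ structures with odd invariant, all in one coset of $\Lambda$ and distinct modulo $2\Lambda$. By Lemma 3.4 they give at least $2^{g^2-\nu}$ patterns. For $g>1200$ this exceeds $(n+1)^{3\nu}$. ∎

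### 3.4. $\mathbb Z_p$-actions for odd $p$

**Proposition 3.6.** *If $g\ge37$, then $X$ has no smooth action of odd prime order.*

*Proof.* Call two components $C,C'$ of $X^G$ equivalent if $z_C(L)=z_{C'}(L)$ whenever $c_1(L)\in\Lambda$. We call the equivalence classes *blocks*. For a block $\beta$, let $D_\beta$ and $I_\beta$ be the sums of its local terms. Distinct characters $z_\beta$ are linearly independent. So Theorem 2.4 and Proposition 2.5 give, for the lift $\mathfrak s$ of each vertex,
$$2\operatorname{Re}D_\beta(\mathfrak s)+I_\beta=0\quad\text{for every block }\beta.\tag{3.3}$$

Call a block *small* if it consists of one point, two points, or one sphere. We claim that $D_\beta(\mathfrak s)\ne0$ for every small block. Otherwise $D_\beta=I_\beta=0$ by (3.3).

- For one point, $D_\beta\ne0$ by Proposition 2.5(1).
- For a sphere, $I_\beta=0$ forces $\sin^2(\vartheta/2)\in\{\frac12,1\}$, which is impossible for odd $p$.
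- For two points, $D_\beta=0$ makes $z/z'$ real. Hence $z=z'$ and $s'_+-s'_-=-(s_+-s_-)$. Then $I_\beta=0$ gives $s'_+=s_+$, so $2s_+=s_-+s'_-$. Two equal sums of four $p$-th roots of unity have the same terms. Thus $s_-=s_+$, a contradiction.

This proves the claim. Now fix a vertex of $\Pi$ in $K_0+\Lambda$, with lift $\mathfrak s$. The lifts of the other vertices in $K_0+\Lambda$ have the form $\mathfrak s+L$ with $c_1(L)\in\Lambda$. By (3.3), the real part of $z_\beta(L)D_\beta(\mathfrak s)$ is the same for all of them. Hence **on each small block, $z_\beta(L)$ takes at most two values**.

By Lemma 3.4, $w$ has rank at least $2g^2-\nu$, so there are at least $2g^2-\nu+1$ blocks. A block which is not small has total Betti number at least $3$. Since $n=4g^2+\nu+3$, there are at most $g^2+\nu+1$ such blocks. Let $w'$ be obtained from $w$ by keeping only the small blocks and omitting the $2g$ planes $\Lambda_{ij}$ which contain some $U_i$ or $U_i'$. Its rank satisfies
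$$\rho\ge(2g^2-\nu)-(g^2+\nu+1)-4g=g^2-36g-3\ge7.$$

Let the vertex vary only in the remaining planes. An element of the image of $w'$ is determined by its values on a suitable set of $\rho+1$ small blocks. So $w'(L)$ takes at most $2^{\rho+1}$ values.

On the other hand, in each of these planes $L$ runs independently through the vertices of a hexagon. In the basis $2NT^1_{ij},\,4NT^2_{ij}$, which is a basis modulo $p$, they are a translate of
$$(0,0),\ (1,0),\ (3,1),\ (3,2),\ (2,2),\ (0,1).$$
Modulo any odd prime at least five of these points are distinct, and every nonzero linear function takes at least three values on them. Add the planes one at a time, and project each hexagon modulo the image of the earlier planes. A plane which raises the rank by $1$ multiplies the number of values of $w'(L)$ by at least $3$. A plane which raises it by $2$ multiplies that number by at least $5$. So there are at least $5^{\rho/2}$ values. This exceeds $2^{\rho+1}$ for $\rho\geq7$. ∎

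Propositions 3.5 and 3.6 prove Theorem 1.1.

## 4. An equivariant theory of $U(3)$-monopoles

We return to the setting of Section 2, with $p$ odd. Fix an invariant metric and a number $q>4$. Configurations are of class $W^{1,q}$.

### 4.1. A review of the Seiberg–Witten theory

Let $\mathcal B(\mathfrak s)$ be the space of invariant irreducible Seiberg–Witten configurations modulo invariant gauge transformations. It has the weak homotopy type of $\mathbb{CP}^\infty$. For any invariant perturbation without reducible solutions, the compact moduli space $M(\mathfrak s)$ defines a class in $H_{2\delta(\mathfrak s)}(\mathcal B(\mathfrak s))$. This class is $\overline{SW}(\mathfrak s)$ times a generator.

We need the blow-up formula for $X/G$. In the following form it is a consequence of the gluing and localization formulas of [B2, §§6.6, 8].

**Lemma 4.1.** *Let $\hat X$ be the equivariant blow-up of $X$ along an orbit. Let $\hat{\mathfrak s}$ and $\mathfrak s$ be $G$-spin$^c$ structures on $\hat X$ and $X$ which agree away from the orbit. Then $\hat{\mathfrak s}$ is basic if and only if $\mathfrak s$ is basic and $\delta(\hat{\mathfrak s})\ge0$.*

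If the exceptional classes have coefficient $1$ in $c_1(\hat{\mathfrak s})$, then $\delta(\hat{\mathfrak s})=\delta(\mathfrak s)$. If the orbit is free and they have coefficient $3$, then $\delta(\hat{\mathfrak s})=\delta(\mathfrak s)-1$.

### 4.2. Monopoles with three spinors

Fix three $G$-spin$^c$ structures $\mathfrak w_i$, with spinor bundles $W_i^\pm$ and invariant spin$^c$ connections. Fix a Hermitian bundle $E$ of rank three with invariant $c_1(E)$. A configuration consists of a unitary connection $A$ on $E$ and a triple $\phi=(\phi_1,\phi_2,\phi_3)$ with $\phi_i\in\Gamma(W_i^+\otimes E)$.

Identify $i\Lambda^+$ with the trace-free Hermitian endomorphisms of each $W_i^+$. Put $\mu(\phi)=\sum_i(\phi_i\phi_i^*)_0$, where the trace-free part is taken in the spinor factor only. Choose a harmonic self-dual form $\omega\ne0$, which is automatically invariant, and put $\Omega=i\omega\otimes1_E$. The equations are
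$$D_A\phi_i=0,\qquad F_A^+=\mu(\phi)-r\Omega.\tag{4.1}$$

We call a configuration *full* if at some point there are covectors $\theta_i\in(W_i^+)^*$ for which $\theta_1\phi_1,\theta_2\phi_2,\theta_3\phi_3$ is a basis of the fibre of $E$. A full configuration has trivial stabilizer in the gauge group.

We do not claim a bound for all solutions. What we have is a gap.

**Lemma 4.2.** *There is a constant $C$ such that, for all large $r$, every solution with $\|\phi\|_{L^2}^2\le r^{3/2}$ is full and satisfies $\|\phi\|^2_{L^4}\le Cr$. The constants do not depend on $c_2(E)$.*

*Proof.* We have $\sum_i\langle F_A^+\phi_i,\phi_i\rangle=|F_A^+|^2+r\langle F_A^+,\Omega\rangle$. The integral of $\langle F_A^+,\Omega\rangle$ is a multiple of $c_1(E)\cdot[\omega]$. The Weitzenböck formula therefore gives
$$\int|\nabla_A\phi|^2+|\mu(\phi)-r\Omega|^2\le C(\|\phi\|_{L^2}^2+r).\tag{4.2}$$
By the Kato and Sobolev inequalities, $\|\phi\|_{L^4}^2$ satisfies a bound of the same form.

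Let $\pm\kappa$, with $\kappa\geq0$, be the eigenvalues of $r\Omega$ at a point. Let $Y$ be the set where $\mu(\phi)-r\Omega$ has operator norm at least $\kappa/4$. By (4.2), $\int_Y|\omega|^2\le Cr^{-1/2}$. The zero set of $\omega$ has measure zero, so $\operatorname{vol}Y\to0$ uniformly as $r\to\infty$.

At a point outside $Y$, split the spinors into eigenvectors of $\omega$. Then $\phi$ becomes a pair of $3\times3$ matrices $\alpha,\beta$. The blocks of $\mu(\phi)$ are $\pm\frac12(\alpha\alpha^*-\beta\beta^*)$, $\alpha\beta^*$ and $\beta\alpha^*$. The diagonal blocks give $\alpha\alpha^*\ge\kappa$. Thus $\alpha$ is invertible, and the configuration is full. The off-diagonal blocks give $\|\beta\|\le\sqrt\kappa/4$, and then $|\phi|^2\le Cr$. Consequently
$$\|\phi\|_{L^2}^2\le Cr+C(\operatorname{vol}Y)^{1/2}(\|\phi\|_{L^2}^2+r).$$
For large $r$ this gives $\|\phi\|^2_{L^2}\le C'r$, and the $L^4$ bound follows. ∎

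We fix a large $r$ from now on.

### 4.3. Perturbations and compactness

For smooth sections $\theta=(\theta_i)$ of the bundles $(W_i^+)^*$, put
$$\psi_\theta=(1+\nabla_A^*\nabla_A)^{-1}\Big(\sum_i\theta_i\phi_i\Big)\in W^{2,q}(E).$$
Kato's inequality gives $\|\psi_\theta\|_{L^\infty}\le C\|\theta\|_{L^\infty}\|\phi\|_{L^4}$, with $C$ independent of $A$.

We allow two kinds of perturbation. One adds $i\upsilon\otimes\psi_\theta\psi_\theta^*$ to the curvature equation, with $\upsilon\in\Omega^+(X)$. The other adds $v\otimes\psi_\theta$ to the $i$-th Dirac equation, with $v\in\Gamma(W_i^-)$. Let $\mathcal P$ be their real span. We also allow absolutely convergent series of such terms, measured by $\|\upsilon\|_{L^\infty}\|\theta\|_{L^\infty}^2$ and $\|v\|_{L^\infty}\|\theta\|_{L^\infty}$. These are smooth gauge-equivariant maps to $L^q$ with compact derivatives.

**Lemma 4.3.** *At a full configuration, the vectors $\psi_\theta(y)$ span $E_y$ for every $y\in X$. Hence the values of $\mathcal P$ are dense in the $L^q$ target of the equations. The same holds for irreducible Seiberg–Witten configurations.*

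*Proof.* Suppose that $e\in E_y$ is orthogonal to all $\psi_\theta(y)$. Let $\gamma$ be the integrable solution of $(1+\nabla_A^*\nabla_A)\gamma=e\,\delta_y$. It is $L^2$-orthogonal to every $\sum\theta_i\phi_i$, so it vanishes on an open set. Away from $y$, in a local Coulomb gauge, it satisfies $|\Delta\gamma|\le C(|\gamma|+|\nabla\gamma|)$. Unique continuation gives $\gamma=0$, and so $e=0$. ∎

Let $E_\ell$ be the bundle with $c_1(E_\ell)=c_1(E)$ and $c_2(E_\ell)=c_2(E)-\ell$. An *ideal solution of level* $\ell\ge0$ is a gauge class of solutions on $E_\ell$ together with a point of $\operatorname{Sym}^\ell X$.

We use the Uhlenbeck topology. Convergence means convergence modulo gauge in $W^{1,q}_{\rm loc}$ away from the marked points of the limit, together with weak convergence of the measures $|F_A|^2+8\pi^2\sum\delta_x$. We also require convergence of $\|\phi\|_{L^4}$. Fullness is an open condition.

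**Lemma 4.4.** *Consider ideal solutions for a convergent sequence of perturbations, with $\|\phi\|_{L^4}$ bounded. A subsequence converges to an ideal solution for the limiting perturbation.*

*Proof.* The perturbation terms are bounded in $L^\infty$. Pair the weak Weitzenböck formula for $\phi_i$ with $|\phi|^{2k}\phi_i$ and sum over $i$. The term $|\phi|^{2k}|\mu(\phi)|^2$ has the favourable sign, so
$$\int|\phi|^{2k}|\nabla_A\phi|^2\le C(1+k)^2\int(1+|\phi|)^{2k+2}.$$
Moser iteration bounds $\phi$, and hence $F_A^+$, in $L^\infty$. The Chern–Weil formula then bounds $\|F_A\|_{L^2}$ and the level.

We use Uhlenbeck's theorems for connections with these two bounds ([U]; see [D2, §5.5] and [Kro, §3] for perturbed equations). A subsequence converges weakly in $W^{1,q}_{\rm loc}$ away from finitely many points. The limit extends to a $W^{1,q}$ connection on a bundle with the same $c_1$. The energy lost at each point is a positive multiple of $8\pi^2$, and these multiples account for the drop in $c_2$.

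The spinors subconverge locally by elliptic estimates. The sections $\psi_\theta$ are bounded in $L^\infty$, in $W^{1,2}$ and in $W^{2,q}_{\rm loc}$. Points have zero capacity, so their limits are the sections $\psi_\theta$ of the limiting configuration. Thus the perturbation terms converge locally uniformly, and ellipticity in Coulomb gauge makes the convergence strong. Finally, a bounded solution of the Dirac equation on a punctured ball is a solution across the puncture. ∎

### 4.4. Symmetries

Let $\Phi=(\mathbb Z_p)^3$ act by multiplying the $\phi_i$ by $p$-th roots of unity, and put $\Gamma=G\times\Phi$. Let $P$ be a finite-dimensional real representation of $\Gamma$ with an equivariant linear map to $\mathcal P$. Denote by $\mathcal U_P$ the space of pairs consisting of a point of $P$ and a full ideal solution of the corresponding equations. By Lemma 4.4 this is a locally compact $\Gamma$-space. By Lemma 4.2,
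$$\mathcal M=\{\text{ideal solutions of (4.1) with }\|\phi\|_{L^2}^2<r^{3/2}\}$$
is a compact open subset of $\mathcal U_0$.

We now take $E=L_1\oplus L_2\oplus L_3$ for $G$-line bundles $L_i$, and put $\mathfrak s_i=\mathfrak w_i+L_i$. For a triple $J=(J_1,J_2,J_3)$ of $G$-line bundles with $\sum c_1(J_i)=0$, the bundle $\bigoplus(L_i+J_i)$ has level
$$\ell(J)=\sum_i\big(\tfrac12J_i^2+J_i\cdot L_i\big).\tag{4.3}$$

**Lemma 4.5.** *The fixed set $\mathcal M^\Gamma$ is a finite disjoint union of the compact sets*
$$\mathcal F_J=M(\mathfrak s_1+J_1)\times M(\mathfrak s_2+J_2)\times M(\mathfrak s_3+J_3)\times(\operatorname{Sym}^{\ell(J)}X)^G,\qquad\ell(J)\ge0.$$
*If $C$ is a fixed surface, the isotropy representation of the bundle along $C$ is locally constant on $\mathcal M^G$.*

*Proof.* A group which fixes the gauge class of a full configuration lifts uniquely to the bundle so as to preserve the configuration. The lift of $\Phi$ splits the bundle into parallel eigenbundles, with the $\phi_i$ in three different ones. By fullness these are line bundles, and (4.1) becomes three perturbed Seiberg–Witten equations. The lift of $G$ makes the summands $G$-line bundles.

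Conversely, a sum of three such solutions has $|\phi|^2\le Cr$ by the maximum principle. So it lies in $\mathcal M$, and none of its summands is reducible. Only finitely many $J$ occur because the curvature is bounded in $L^2$.

For a convergent sequence in $\mathcal M^G$, the lifts of $G$ converge away from finitely many points to the lift for the limit. This proves the last statement. ∎

Fix $x_0\in X^G$. The lines $\det E_{x_0}$ form a $\Gamma$-line bundle over $\mathcal U_P$. Indeed, the determinant connections do not bubble: by abelian Hodge theory they converge modulo gauge on all of $X$. So we get local trivializations by transporting $\theta_1\phi_1\wedge\theta_2\phi_2\wedge\theta_3\phi_3$ to $x_0$ from an unmarked point where it is nonzero.

## 5. Proof of Main Theorems

### 5.1. Equivariant cohomology

We use Čech cohomology with coefficients in $\mathbb F_p$. For $P'\subset P$ there is a Gysin map
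$$j_!:H^*_{\Gamma,c}(\mathcal U_{P'})\to H^*_{\Gamma,c}(\mathcal U_P).$$
It extends a class to a neighbourhood and multiplies it by a Thom class of $P/P'$ with small support.

**Lemma 5.1.** *There are $H^*(B\Gamma)$-linear maps $\int_P:H^*_{\Gamma,c}(\mathcal U_P)\to H^*(B\Gamma)$ with $\int_P\circ j_!=\int_{P'}$. On an invariant open set of level zero which is cut out transversally, $\int_P$ is the usual equivariant integration.*

*Proof.* Approximate $B\Gamma$ by a product $B$ of four lens spaces, with $\Gamma$-cover $\tilde B$. Add a further perturbation $\eta(b)$ depending equivariantly on $b\in\tilde B$. Since $\Gamma$ acts freely on $\tilde B$, Lemma 4.3 provides a separable Banach space of such $\eta$ with dense values at every full configuration and every $b$. Let $\mathcal U^\eta$ be the quotient by $\Gamma$ of the space of full ideal solutions parametrized by $P\times\tilde B$.

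By the Sard–Smale theorem, for generic $\eta$ the solutions on each $E_\ell$ form a manifold. Let $m$ be its expected dimension for $\ell=0$. Lowering $c_2$ by one lowers the index of the connection part by $12$, and raises the real index of each Dirac operator by $2$. So the part of $\mathcal U^\eta$ of level $\ell\geq1$ is a finite union of manifolds of dimension at most
$$m-6\ell+4\ell\le m-2.$$
This is why we use rank three rather than rank two.

The level zero part is oriented by [D1] and the complex structures on the Dirac indices. The group $\Gamma$ has odd order, so it preserves the orientation of the determinant line. Hence $\mathcal U^\eta$ has a Borel–Moore fundamental class. The same dimension count applies to a generic path of perturbations.

Let $\alpha\in H_c^m(\mathcal U^0)$. In the space of full ideal solutions for all $\eta$, choose a closed neighbourhood of the support of $\alpha$ which is proper over the space of $\eta$. This is possible by Lemma 4.4. By continuity of Čech cohomology, $\alpha$ extends, relative to the frontier, to the part of this neighbourhood where $\eta$ is small. Any two extensions agree for smaller $\eta$.

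Evaluate the extension on the fundamental class for a small generic $\eta$. Generic paths show that the result $\langle\alpha\rangle$ is independent of the choices. For $\alpha$ of any degree, define $\int_P\alpha\in H^*(B)$ by
$$\Big(\Big(\int_P\alpha\Big)\beta\Big)[B]=\langle\alpha\beta\rangle\qquad(\beta\in H^*(B)).$$

For generic $\eta$, restricting to $P'$ or to smaller lens spaces cuts the level zero manifold transversally. A fundamental class is determined by its restriction to level zero. This gives the Gysin formula and compatibility as $B$ grows. The last assertion follows from the implicit function theorem. ∎

Modulo nilpotent elements, $H^*(B\Gamma)=\mathbb F_p[u,t_1,t_2,t_3]$, where $u$ comes from $G$ and the $t_i$ from $\Phi$. By the localization theorem [AP], restriction to the $\Gamma$-fixed set becomes an isomorphism after inverting all nonzero linear forms. So an integral over $\mathcal M$ is a sum of *contributions* of the sets $\mathcal F_J$.

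The next lemma takes the place of a gluing theorem.

**Lemma 5.2.** *Let $\xi$ be the equivariant Chern class of $\det E_{x_0}$, twisted by any character of $\Gamma$. If some $\mathfrak s_i+J_i$ is not basic, then $\mathcal F_J$ contributes zero to $\int\xi^k$, whatever its level.*

*Proof.* Assume that $\mathcal F_J\ne\emptyset$ and that $\mathfrak s=\mathfrak s_1+J_1$ is not basic. Write $\mathcal F_J=M(\mathfrak s)\times Y$. We use only $G$-invariant perturbations which are built from $\phi_1$ and do not enter the second or third Dirac equation. They are $\Gamma$-invariant, and on a split configuration they affect only the first summand.

For a finite-dimensional space $P$ of such perturbations, let $M_P$ be the transversally cut out part of the irreducible invariant Seiberg–Witten moduli space of $\mathfrak s$ parametrized by $P$. Choose $P_0$ with $M(\mathfrak s)\subset M_{P_0}$. Let $M'\subset M_{P_0}$ be the fibre over a small regular value. We claim that $[M']=0$ in $H_*(M_P;\mathbb F_p)$ for some $P\supset P_0$.

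Since $\mathfrak s$ is not basic, $M'$ bounds modulo $p$ in a compact subset of $\mathcal B(\mathfrak s)$. By Lemma 4.3 there is a finite-dimensional invariant space of sections $\theta$, including those used in $P_0$, such that the $\psi_\theta$ have no common zero for configurations in a neighbourhood $\mathcal B'$ of this compact set.

Let $\mathbf P$ be the Banach space of invariant perturbations formed from these $\theta$ with coefficients $\upsilon,v$ in $L^q$. At each point of $\mathcal B'$ it maps onto the invariant $L^q$ target, as one sees by dividing by $\sum|\psi_\theta|^2$ over a basis and averaging over $G$. So the universal moduli space $\mathbf M\subset\mathcal B'\times\mathbf P$ is an affine bundle over $\mathcal B'$. Hence $M'$ bounds a chain modulo $p$ in $\mathbf M$.

The projection $\mathbf M\to\mathbf P$ is Fredholm. Choose a finite-dimensional $P_1\supset P_0$ with smooth coefficients such that $\mathbf M\to\mathbf P/P_1$ is a submersion near the chain. On the chain, approximate this map, relative to $M'$, by a map into a finite-dimensional space $P/P_1$ with smooth coefficients. Lifting the short linear homotopy moves the chain into $M_P$. This proves the claim.

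The Thom class of $P$ pulls back to a class in $H_c^*(M_P)$ supported near $M(\mathfrak s)$. It is Poincaré dual to $[M']$, so it is zero. Abelian solutions do not bubble, so $M_P\times Y$ is an open subset of $\mathcal U_P^\Gamma$. The class $\xi$ extends over it.

Let $\alpha$ be the localized class on $\mathcal M$ which restricts to $\xi^k$ on $\mathcal F_J$ and to zero on the rest of the fixed set. The restriction of $j_!\alpha$ to $\mathcal U_P^\Gamma$ is $\xi^k$ times the Thom class just considered, extended by zero. Thus $j_!\alpha=0$ by the localization theorem, and $\int_0\alpha=\int_Pj_!\alpha=0$. ∎

Now let $\ell(J)=0$, and put $L_i'=L_i+J_i$. Along $\mathcal F_J$, the index of the linearized equations is a trivial real virtual representation plus
$$\sum_{i,j}D(\mathfrak w_i+L'_j)\otimes\mathbb C_{t_i-t_j}+\sum_{i<j}I(L'_j-L'_i)\otimes\mathbb C_{t_i-t_j}.\tag{5.1}$$
Let $e_J\in\mathbb F_p(u,t_1,t_2,t_3)$ be the Euler class of the part of (5.1) on which $\Gamma$ acts nontrivially. Its order of vanishing along $t_1=t_2$ is
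$$n_J=D(\mathfrak w_1+L_2')^G+D(\mathfrak w_2+L'_1)^G+I(L_1'-L_2')^G.\tag{5.2}$$

Call $J$ *admissible* if $\sum c_1(J_i)=0$, $\ell(J)\ge0$, and all $\mathfrak s_i+J_i$ are basic.

**Proposition 5.3.** *Choose a set $\mathcal J$ and an integer $k$ in one of two ways.*

- *$\mathcal J$ is the set of all admissible triples, and $k=0$.*
- *$\mathcal J$ is the set of admissible triples for which $\bigoplus L_i'$ and $\bigoplus L_i$ have the same isotropy representation along a given fixed surface $C$, and $k\geq0$.*

*Suppose that every $J\in\mathcal J$ has level zero, and that its three numbers $\delta(\mathfrak s_i+J_i)$ are $k,0,0$. Then*
$$\sum_{J\in\mathcal J}\frac{\epsilon_J\prod_i\overline{SW}(\mathfrak s_i+J_i)}{e_J}$$
*has no pole along $t_1=t_2$. The signs $\epsilon_J$ depend only on the classes $c_1(J_i)$.*

*Proof.* In the first case we integrate $1$ over $\mathcal M$ and obtain a polynomial.

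In the second case take $x_0\in C$. Restriction from $\mathcal M$ to $\mathcal M^G$ becomes an isomorphism after inverting only the linear forms which involve $u$. By Lemma 4.5, the part of $\mathcal M^G$ with the given isotropy is open and closed. Integrate $\xi^k$ times the class which restricts to its characteristic function. The result has no pole along $t_1=t_2$. Here we twist $\xi$ so that on each $\mathcal F_J$ with this isotropy it restricts to $x_1+x_2+x_3$, the sum of the generators of the groups $H^2(\mathcal B(\mathfrak s_i+J_i))$.

In both cases, Lemma 5.2 shows that only the $J\in\mathcal J$ contribute. These have level zero. By Lemma 4.3 we can choose $P$ such that $\mathcal U_P$ is a transversally cut out manifold near $\mathcal F_J$. Lemma 5.1 and the localization formula for manifolds now compute the contribution. It is the integral over $\prod_i[M(\mathfrak s_i+J_i)]$ of $\pm\xi^k$ divided by the Euler class of the moving part of the index bundle.

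The class $\xi^k$ has top degree. So only the value $e_J$ of that Euler class at a point matters, and $\xi^k$ integrates to $\prod_i\overline{SW}(\mathfrak s_i+J_i)$. The sign compares the orientation of the determinant line with the one given by the complex structures in (5.1) and a fixed orientation of $H^0\oplus H^+$. This comparison does not involve the lifts of $G$. ∎

### 5.2. Proof of Theorem 2.3

If $K$ is exposed by $\lambda$ and $K+2x\in\mathfrak B$, then by definition
$$\tfrac12x^2+x\cdot(\tfrac12K+\lambda)\le0,\quad\text{with equality only for }x=0.\tag{5.3}$$

**(1)** Let $K$ be exposed, and let $\mathfrak s$ be a basic lift. Blowing up a fixed point with weights $(a,b)$ produces one with weights $(a,b-a)$. So finitely many blow-ups at fixed points produce a fixed surface $C$. Blow up $k=\delta(\mathfrak s)$ free orbits as well, and call the result $\hat X$.

We apply Proposition 5.3 on $\hat X$. In both applications below, all $c_1(L_i)$ vanish and every $c_1(\mathfrak s_i)$ has component $K$ in $H^2(X)$.

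For an admissible $J$, write $c_1(J_i)=x_i'+x_i''$, where $x_i'\in H^2(X)$ and $x_i''$ lies in the negative definite exceptional lattice. Lemma 4.1 gives $K+2x_i'\in\mathfrak B$. Summing (5.3) and using $\sum x_i'=0$ gives $\sum(x'_i)^2\le0$, with equality only if all $x'_i$ vanish. Since $\ell(J)=\frac12\sum J_i^2\ge0$, all $c_1(J_i)$ vanish. Thus the $J_i$ are characters of $G$, and $\ell(J)=0$.

Let $\hat{\mathfrak s}$ extend $\mathfrak s$ with coefficient $1$ on all exceptional classes. Let $\check{\mathfrak s}$ be the same, but with coefficient $3$ on the free orbits. Both are basic, with $\delta(\hat{\mathfrak s})=k$ and $\delta(\check{\mathfrak s})=0$.

Take $(\mathfrak w_1,\mathfrak w_2,\mathfrak w_3)=(\hat{\mathfrak s},\check{\mathfrak s},\check{\mathfrak s})$ and all $L_i=0$. The isotropy condition along $C$ leaves only $J=0$. By (5.2),
$$n_0=(h+k)+h-2h=k.$$
The single term in Proposition 5.3 is nonzero and has a pole of order $k$. Hence $\delta(\mathfrak s)=0$.

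Suppose now that $\mathfrak s+\gamma$ is also basic, for a nontrivial character $\gamma$. By what we have just proved, it also has $\delta=0$. Take all $\mathfrak w_i=\hat{\mathfrak s}$ and $(L_1,L_2,L_3)=(\gamma,0,0)$. The isotropy condition leaves the three triples
$$L'=(\gamma,0,0),\quad(0,\gamma,0),\quad(0,0,\gamma).$$
They have the same sign and the same nonzero numerator. Since $I(\pm\gamma)^G=0$, their numbers $n_J$ are $2h$, $2h$ and $0$.

By (5.1), the second Euler class is the first with $t_1$ and $t_2$ exchanged. No sign appears, because $I(\gamma)$ has even rank. The pole order $2h$ is even, so the leading terms of the two poles are equal. As $p$ is odd, they do not cancel. This contradicts Proposition 5.3, so the basic lift is unique.

**(2)** Work on $X$ with the triples $(\mathfrak s_1,\mathfrak s_2,\mathfrak s_2)$ and $(L_1,L_2,L_3)=(L,0,0)$. Put $K_3=K_2$ and $\lambda_3=\lambda_2$. The class $\frac12K_i+\lambda_i-c_1(L_i)$ is independent of $i$. So for admissible $J$, formula (4.3) becomes
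$$\ell(J)=\sum_i\Big(\tfrac12J_i^2+J_i\cdot(\tfrac12K_i+\lambda_i)\Big).$$
By (5.3), all $c_1(J_i)$ vanish. By part (1), $J=0$ and all $\delta(\mathfrak s_i)=0$. The first case of Proposition 5.3 gives $n_0\le0$, which is the required inequality. ∎

### 5.3. Proof of Theorem 2.4

Sum the inequality of Theorem 2.3(2) over the $p$ lifts of $c_1(L)$. By (2.1) we get
$$d(K_1)+d(K_2)\le\tfrac12L\cdot(K_1-K_2).\tag{5.4}$$

**Step 1: $d\le0$ on $\mathfrak B$, and the set $\mathfrak B_0=\{K\in\mathfrak B:d(K)=0\}$ has convex hull $\Pi$.**

Taking $K_1=K_2$ and $\lambda_1=\lambda_2$ in (5.4) shows that $d\le0$ on exposed classes. Consider the points of $\mathfrak B$ where $d$ is maximal. Every vertex of their convex hull is exposed by a small $\lambda$. Hence $d\le0$ on all of $\mathfrak B$.

By Lemma 2.1, the vertices of $\Pi$ lie in $\mathfrak B_0$. So the maximum of $d$ is $0$, and every vertex of the hull of $\mathfrak B_0$ is exposed. By Theorem 2.3(1) and Lemma 2.1, such a vertex has $SW\not\equiv0$, so it lies in $\Pi$.

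**Step 2: every class in $\mathfrak B$ is orthogonal to $\Lambda$.**

Suppose not. Then for some $T=\pm T_\alpha$, the function $a(K)=\frac12K\cdot T$ takes a positive value on $\mathfrak B$. It vanishes on $\mathfrak B_0$, so
$$\kappa_0=\min\{-d(K)/a(K):K\in\mathfrak B,\ a(K)>0\}$$
is positive. Choose $\kappa$ with $\max(\kappa_0,1)<\kappa<\kappa_0+1$. The function $d+(\kappa-1)a$ is maximal exactly on $\mathfrak B_0$. The function $d+\kappa a$ is maximal on a set $\mathfrak B_1$ on which $a>0$.

Choose a generic $T'\in\Lambda\otimes\mathbb R$. The points of $\mathfrak B_1$ which maximize $K\cdot T'$ all have the same pairings with $\Lambda$. Among them choose $K^*$ with $|K^*\cdot K_0|$ maximal. Replacing $K_0$ by $-K_0$ if necessary, assume that $K^*\cdot K_0\ge0$. Let $K'$ be a generic real class close to $K^*$, and put
$$\eta=\varepsilon_1T'+\varepsilon_2K_0+\varepsilon_3K',\qquad 1\gg\varepsilon_1\gg\varepsilon_2\gg\varepsilon_3>0.$$

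Then $\kappa T+\eta$ exposes a class $K_1\in\mathfrak B_1$ which has the same pairings with $\Lambda$ and $K_0$ as $K^*$. Also $(\kappa-1)T+\eta$ exposes a vertex $K_2$ of $\Pi$ which maximizes the pairing with $K^*$ on the face $K_0+\sum m_\alpha[-T_\alpha,T_\alpha]$. Therefore
$$K_1\cdot K_2=K_1\cdot K_0+\sum_\alpha m_\alpha|K_1\cdot T_\alpha|\ge(c+2)\,K_1\cdot T.$$

Apply (5.4) with $c_1(L)=\frac12(K_1-K_2)+T$. We have $K_1^2=c+8d(K_1)$, $K_2^2=c$ and $K_2\cdot T=0$. The inequality becomes
$$K_1\cdot K_2\le c+2d(K_1)+K_1\cdot T\le c+K_1\cdot T.$$
Since $K_1\cdot T\ge1$, the two estimates contradict each other.

**Step 3: the identity.**

Let $K$ be a vertex of $\Pi$, exposed by $\lambda$, and let $\mathfrak s$ be its basic lift. Let $c_1(L)\in\Lambda$. By Step 2, $K$ is also exposed by $\lambda+c_1(L)$. Apply Theorem 2.3(2) with $\mathfrak s_1=\mathfrak s_2=\mathfrak s$ to all $p$ lifts of $c_1(L)$. It shows that every character of $G$ has nonpositive multiplicity in
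$$D(\mathfrak s+L)+\overline{D(\mathfrak s-L)}+I(L).$$
By (2.1), this virtual representation has dimension $2d(K)=0$. Hence it is zero. ∎
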